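\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{main_thm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\HH{\mathbb H}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\cl{\textnormal{cl}}
\def\vol{\textnormal{vol}}
\newcommand{\hull}[1]{\langle #1\rangle}

\begin{document}

\title{Laws and bounded cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A law forces a power saving in the commutator length of powers, but does not force bounded cohomology to vanish in any degree above two.
\end{abstract}

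\maketitle

A nontrivial word $w$ in a free group is a {\em law} for a group $G$ if every substitution of elements of $G$ into $w$ gives the identity. For $g\in[G,G]$, write $\cl(g)$ for the smallest number of commutators with product $g$. Calegari \cite{Calegari_laws} proved that $\cl(g^n)=o(n)$ in any group with a law. An equivalent form of his theorem is that all such groups have $H^2_b(G;\R)=0$, where $H^*_b$ is bounded cohomology.

One can ask for a rate in the first statement, and for higher degrees in the second. We obtain a rate, and show that vanishing fails in every higher degree. Below, $\Gamma^n$ is the subgroup generated by the $n$th powers in $\Gamma$, and $\|M\|$ is simplicial volume.

\begin{main_thm}\
\begin{enumerate}
\item For every word $w\ne\textnormal{id}$ there are $C,\epsilon>0$ such that, in every group $G$ with law $w$,
$$\cl(g^n)\le C\,\cl(g)\,n^{1-\epsilon}\qquad\text{for all }g\in[G,G]\text{ and }n\ge1.$$
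\item Let $M$ be a closed oriented hyperbolic manifold of dimension $d\ge3$, let $\Gamma=\pi_1(M)$, and let $\epsilon>0$. For all sufficiently large odd $n$, the image of $[M]$ in $H_d(\Gamma/\Gamma^n;\R)$ has $\ell^1$-seminorm at least $(1-\epsilon)\|M\|$.
\end{enumerate}
\end{main_thm}

The seminorm in (2) is at most $\|M\|$, so the bound is asymptotically sharp. For $d=2$ it is zero for every $n$, by Calegari's theorem.

\begin{corollary}\label{cor}
Let $n$ be odd and sufficiently large. There is a countable group of exponent $n$ for which $H^d_b(\,\cdot\,;\R)$ is infinite dimensional for every $d\ge3$. Moreover, the free Burnside group $B(r,n)$ has $H^3_b(B(r,n);\R)\neq0$ for every $r\ge2$.
\end{corollary}

Thus the positive degrees in which every group with a law has vanishing real bounded cohomology are exactly $1$ and $2$.

Calegari's theorem has been applied to verbal wreath products by Bogliolo \cite{Bogliolo}, but I know of no earlier group with a law and with nonzero real bounded cohomology in a positive degree. The closest precedent for (2) is the work of Fujiwara--Manning \cite{FM} on simplicial volume after a single Dehn filling. Here there are infinitely many successive fillings, and the difficulty is to avoid losing a fixed factor at each one. Two of our devices have well known ancestors. Averaging over choices so that they converge exponentially comes from Mineyev \cite{Mineyev}. Cutting simplices at peripheral subsets is in the spirit of Hull--Osin \cite{HO} and Frigerio--Pozzetti--Sisto \cite{FPS}.

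We start with what is needed in degree two. For general background see \cite{Calegari_scl} and \cite{Frigerio}.

\begin{lemma}[consequence of \cite{Calegari_laws}]\label{two}
Suppose $G$ has a law. Then $H^2_b(G;\R)=0$. Also, for $x,y\in G$, some product of conjugates of $x^q$, $y^q$ and $(xy)^{-q}$ has commutator length $o(q)$ as $q\to\infty$.
\end{lemma}
\begin{proof}
By \cite{Calegari_laws} and Bavard duality \cite{Bavard}, homogeneous quasimorphisms on groups with a law are homomorphisms. The second claim is then Bavard duality for the chain $x+y+(xy)^{-1}$ (\cite{Calegari_scl}, Thm.~2.79).

A bounded $2$-cocycle defines a central extension $\R\times G$, which also has a law, and on which the first coordinate is a quasimorphism. This quasimorphism differs from its homogenization by a bounded function on $G$. That function is, up to sign, a primitive of the cocycle.
\end{proof}

\begin{proof}[Proof of part (1)]
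Let $Q$ be the quotient of the free group on $x,y$ by all values of $w$. By Lemma~\ref{two}, for some $q\ge4$ there is a connected oriented surface $P$ with $-\chi(P)\le q/2$, mapping to $K(Q,1)$, whose three boundary components represent $x^q$, $y^q$ and $(xy)^{-q}$.

Let $G$ have law $w$, and let $\cl(g)=k\ge1$. Then $g$ bounds a surface of genus $k$ in $K(G,1)$, which we divide into $2k-1$ pairs of pants. On each of these, the homomorphism to $G$ factors through $Q$. So each can be replaced by a copy of $P$ bounding the $q$th powers of its cuffs. The copies glue up to a connected surface with a single boundary component $g^q$, and with $-\chi\le(2k-1)q/2$. Hence $\cl(g^q)\le(q/2)\cl(g)$.

Iterating gives $\cl(g^{q^j})\le(q/2)^j\cl(g)$. Expanding $n$ in base $q$, we get $\cl(g^n)\le2q\,\cl(g)\,n^{1-\epsilon}$ with $\epsilon=\log_q2$.
\end{proof}

For part (2), fix $d\ge3$. From now on $C$ and $O(\cdot)$ denote constants depending only on $d$. We write $(x|y)_p$ for the Gromov product, and $[A]$ for the union of the geodesics between points of $A$. We use the construction of periodic quotients due to Delzant--Gromov \cite{DG}, in Coulon's form.

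\begin{lemma}[\cite{Coulon}, \S\S5--7; see also \cite{CSW}, Thm.~4.12]\label{DG}
Let $\delta>0$ be small, let $\lambda_0>0$, and let $X_0$ be $\HH^d$ scaled by a sufficiently small factor. For all sufficiently large odd $n$ there are $\lambda\le\lambda_0$ and surjections $\Gamma=G_0\to G_1\to\cdots$ with direct limit $\Gamma/\Gamma^n$, as follows. Each $G_k$ acts properly and cocompactly on a proper geodesic $\delta$-hyperbolic space $X_k$. If $X$ denotes $X_k$ scaled by $\lambda$, then:
\begin{enumerate}
\item[(i)] There is a space $\dot X$, obtained from $X$ by attaching cones of radius $1$ along an invariant family of subsets $Y_v$, and the inclusion $X\to\dot X$ is $1$-Lipschitz. The open unit ball about the apex $v$ is the open cone on $Y_v$. Radial projection to $X$ stretches paths that stay at distance at least $s>0$ from the apices by a factor bounded in terms of $s$ and $\delta$.
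\item[(ii)] Each $Y_v$ is at Hausdorff distance $O(\lambda)$ from a geodesic line, along which its infinite cyclic stabilizer translates. Different $Y_v$ have no common endpoint.
\item[(iii)] $X_{k+1}$ is the quotient of $\dot X$ by $\ker(G_k\to G_{k+1})$. The projection $\pi$ is a covering away from the apices. It maps $B(x,s)$ isometrically onto $B(\pi x,s)$ whenever $s\le1/20$ and $x$ is at distance at least $2s$ from the apices.
\end{enumerate}
\end{lemma}

In these references the hyperbolicity constant is universal, and the cone radius can be any sufficiently large number. We have divided all distances by that radius. The factor $\lambda$ is a constant times $n_1^{-1/2}$, where $n_1\le n$ is an auxiliary integer that may be taken as large as we like.

In $X_{k+1}$ the apices are at distance at least $2$ from each other, and at least $1$ from $\pi(X)$. The image in $X_k$ of a base point of $X_0$ has trivial stabilizer, and we identify $G_k$ with its orbit.

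We will pass a bounded cocycle from each $G_k$ to the next, together with some extra data. A {\em triangle} is a set of three points, and a {\em simplex} is a set of $d+1$ points, oriented when necessary. A {\em splitting} of a finite set is a partition $A\sqcup B$ with $|A|,|B|\ge2$, and its {\em gap} is the distance from $[A]$ to $[B]$. Let $W$ be the Wasserstein distance on probability measures for the cost $\min\{1,|p-p'|\}$. Put $K=2(d+1)e^4$.

\begin{definition}
A {\em $\kappa$-centered cocycle} on $G_k$ is an invariant alternating cocycle $c:G_k^{d+1}\to\R$, together with an equivariant choice of a probability measure $m(\tau)$ on $X_k$ for each triangle $\tau\subset G_k$, satisfying the following conditions.
\begin{enumerate}
\item[(A)] If $p\in\operatorname{supp}m(\tau)$ and $y,z\in\tau$ are distinct, then $(y|z)_p\le2$.
\item[(B)] For every simplex $\sigma$ we have $|c(\sigma)|+\kappa S(\sigma)\le1$, where $S(\sigma)$ is the maximum of $W(m(\tau),m(\tau'))$ over triangles $\tau,\tau'\subset\sigma$.
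\item[(C)] If a simplex $\sigma$ has a splitting with gap $\ell$, then $|c(\sigma)|\le Ke^{-\ell}$. If $\{x,y\}\sqcup\{z,w\}$ has gap $\ell$, then $W(m(x,y,z),m(x,y,w))\le Ke^{-\ell}$.
\end{enumerate}
\end{definition}

So $m(\tau)$ is a random center for $\tau$, and $c$ can be nearly maximal only on simplices whose triangles nearly agree about their centers.

\begin{proposition}\label{step}
Let $\kappa$ and $\delta$ be small in terms of $d$, and let $\lambda$ be small in terms of $d,\kappa,\delta$. If $(c,m)$ is a $\kappa$-centered cocycle on $G_k$, there is a $\kappa$-centered cocycle $(\bar c,\bar m)$ on $G_{k+1}$ with $\bar c(\pi\sigma)=c(\sigma)$ for all $\sigma$ of diameter at most $1$ in $X_k$.
\end{proposition}

We first deduce the results stated at the outset.

\begin{proof}[Proof of part (2)]
Take $\kappa\le\epsilon$. Let $c$ be $(1-\kappa)/v_d$ times the signed volume of straight simplices in $\HH^d$, where $v_d$ is the supremum of their volumes. Let $m(\tau)$ be uniform on the three points where the incircle of $\tau$ touches its sides. Condition (B) is immediate, and (A) holds once the metric is scaled down.

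Suppose a simplex in $\HH^d$ splits as $A\sqcup B$ with gap $L$. Cut it along the perpendicular bisector of the shortest segment between the convex hulls of $A$ and $B$. The cross section has diameter $O(e^{-L/2})$. Each half is a union of $O(1)$ simplices, each having at least two vertices in the cross section. A simplex with an edge of length $s$ has volume at most $sv_{d-1}$, as one sees by sweeping a facet along that edge. So the total volume is $O(e^{-L/2})$.

Similarly, if $\{x,y\}\sqcup\{z,w\}$ has gap $L$, then the corresponding points of tangency for $\{x,y,z\}$ and $\{x,y,w\}$ are $O(e^{-L/2})$ apart, by exponential convergence of geodesics. Therefore (C) holds after scaling down; note that it is trivial for $\ell\le1$.

Choose a cycle $z$ in the bar complex of $\Gamma$ representing $[M]$, and scale so that its simplices have diameter at most $1$ in $X_0$. By Proposition~\ref{step}, every $G_k$ has a cocycle of norm at most $1$ whose value on the image of $z$ is
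$$(1-\kappa)\vol(M)/v_d=(1-\kappa)\|M\|.$$
The equality is the Gromov--Thurston theorem \cite{Gromov}. Any cycle for $\Gamma/\Gamma^n$ homologous to the image of $z$ lifts, together with the homology, to some $G_k$. Hence its norm is at least $(1-\kappa)\|M\|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By (2) and duality, for $d=3,4,5$ there are groups $Q_d$ of exponent $n$ with a bounded class of degree $d$ that pairs nontrivially with homology. Cross products of such classes have the same property, and every integer $d\ge3$ is a sum of $3$'s, $4$'s and $5$'s. The direct sum of countably many copies of $Q_3\times Q_4\times Q_5$ is the first group required, since classes coming from disjoint sets of coordinates are linearly independent.

If we construct $Q_3$ from the Weeks manifold, it has two generators. Then $Q_3=B(r,n)/H$ for some $H$, and there is an exact sequence
$$H^2_b(H;\R)^{B(r,n)}\to H^3_b(Q_3;\R)\to H^3_b(B(r,n);\R)$$
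(\cite{Monod}, Thm.~12.0.2). The first term is zero by Lemma~\ref{two}.
\end{proof}

It remains to prove Proposition~\ref{step}. The idea is as follows. A simplex in $X_{k+1}$ whose edges avoid the apices can be lifted, and $c$ can be evaluated on the lift. We reduce to this case by cutting at one apex at a time, using a random threshold. A cut usually replaces a simplex by at most one simplex. It produces more only when the triangles of the simplex disagree about their centers, and (B) leaves room to pay for this. Scaling by $\lambda$ then restores that room.

Put $t=1/100$. Fix $F\subset G_{k+1}$ with $|F|\le d+2$, and list in some order the apices $v_1,\dots,v_N$ within distance $1/5$ of $[F]$. By the tree approximation lemma (\cite{GH}, Ch.~2), $[F]$ is a finite tree up to an additive error $O(\delta)$. Attach each $v_i$ to its nearest point by a segment of the appropriate length. Since apices are $2$ apart, the resulting tree $T$ reproduces all distances in $F\cup\{v_1,\dots,v_N\}$ up to $O(\delta)$. For the same reason,
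\begin{equation}\label{sum}
\sum_i e^{-|v_i-o|}=O(1)\qquad\text{for every }o\in T.
\end{equation}
Gaps of subsets of $T$ will be measured in $T$.

For a finite set $\sigma\subset T$, let $\hull\sigma$ be its convex hull. The {\em medians} of $\sigma$ are the medians of its triangles. The {\em leg} of $x\in\sigma$ is the segment from $x$ to $\hull{\sigma\setminus x}$. The {\em foot} of an apex $v$ is the point of $\hull\sigma$ nearest to $v$. When $v$ is understood, $\sigma^x$ denotes $\sigma$ with $x$ replaced by $v$. If the foot of $v$ is on the leg of $x$, then $\sigma^x$ has the same medians and the same positive gaps as $\sigma$.

Call $\sigma\subset F\cup\{v_1,\dots,v_j\}$ {\em $j$-admissible} if $v_i$ is at distance at least $t/4$ from $\hull{\sigma\setminus v_i}$ for all $i\le j$. Admissibility passes to subsets, and to the union of two triangles with a common side. Since apices are $2$ apart, we also have the following.
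\begin{quote}
$(*)$ Let $\sigma$ be $j$-admissible, with $v=v_{j+1}$ within $12t$ of $\hull\sigma$. If $\sigma'\subset\sigma$ and $\hull{\sigma'}$ is at distance at least $t/4$ from $v$, then $\sigma'\cup\{v\}$ is $(j+1)$-admissible.
\end{quote}

For $j=N,\dots,0$ we shall define a cocycle $c_j$ on $j$-admissible simplices, and measures $m_j$ on $X_{k+1}$ for $j$-admissible triangles. Define $S_j$ from $m_j$ as in (B). We shall prove:
\begin{enumerate}
\item[(A$_j$)] Let $p\in\operatorname{supp}m_j(\tau)$, and let $y,z\in\tau$ be distinct. Then $(y|z)_p\le2$. For $v=v_i$ with $i\le j$ we have $|p-v|\ge1$, and if $v\notin\{y,z\}$ then
$$(p|y)_v\ge\min\{(y|z)_v,1/2\}-O(\delta).$$
\item[(B$_j$)] $|c_j|+\kappa S_j\le1$.
\item[(C$_j$)] The inequalities in (C) hold for $c_j,m_j$, with $K/2$ in place of $K$.
\end{enumerate}

\begin{construction}[the case $j=N$]\label{last}
Let $\sigma$ be $N$-admissible. Then $(y|z)_v\ge t/5$ for every apex $v$ and all $y,z\in\sigma\setminus v$. Join the vertices of $\sigma$ by geodesics. At each vertex that is an apex, shorten these geodesics by $t/10$, and connect the new ends by segments of length $O(\delta)$.

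Since triangles are thin, each loop in the resulting connected graph is a product of conjugates of loops of length $O(\delta)$ that stay $t/20$ away from the apices. By Lemma~\ref{DG}(iii) the graph lifts to $\dot X$. This determines a lift of $\sigma$, unique up to $\ker(G_k\to G_{k+1})$. The same argument, with several geodesics for each pair of vertices, shows that it is independent of the choices. It is compatible with passing to subsets.

Choose equivariantly an endpoint of each $Y_v$, and replace each apex in the lift by its chosen endpoint. Call the result $\tilde\sigma\subset G_k\cup\partial X_k$. By (C) and the cocycle identity, $c$ and $m$ extend by continuity to tuples of distinct points of $G_k\cup\partial X_k$. Conditions (A)--(C) persist, up to additive errors $O(\delta)$ in distances. Define
$$c_N(\sigma)=c(\tilde\sigma),\qquad m_N(\tau)=\pi_*m(\tilde\tau).$$
\end{construction}

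\begin{lemma}\label{terminal}
Let $y,z$ be distinct vertices of an $N$-admissible triangle $\tau$. Every point of $\operatorname{supp}m_N(\tau)$ lies in $\pi(X)$, within $\delta$ of the outer end of a (possibly trivial) radial segment of a cone that starts on $[y,z]$.

Moreover $|c_N|+S_N/2\le1$, and for gaps $\ell\ge4$ the inequalities in {\rm(C)} hold for $c_N,m_N$ with $1$ in place of $K$.
\end{lemma}
\begin{proof}
Lift $[y,z]$ to $\dot X$. If $y$ or $z$ is an apex, delete the part in its open cone. The radial projection $\beta$ of what remains is Lipschitz, and satisfies $|\beta(s)-\beta(s')|_X\ge|s-s'|-2$. So $\beta$ is a quasigeodesic with constants independent of $\lambda$.

As $\lambda\to0$, the hyperbolicity constant of $X$ tends to $0$. Hence a geodesic with the same endpoints as $\beta$ lies in an arbitrarily small neighborhood of $\beta$. (The Morse lemma reduces this to paths of bounded length, and a path in a tree covers the arc between its ends.) A geodesic from $\tilde y$ to $\tilde z$ therefore lies arbitrarily close to the union of $\beta$ with $Y_y$ and $Y_z$, when these are defined. With (A), this proves the first claim.

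It also shows that $\pi[\tilde A]$ is within $1+\delta$ of $[A]$ for every $N$-admissible $A$. Since $X_k\to X_{k+1}$ is $\lambda$-Lipschitz, a gap $\ell\ge4$ lifts to a gap at least $(\ell-3)/\lambda\ge\ell/4\lambda$ in $X_k$. For small $\lambda$ this gives the last claim.

If $\tilde\sigma$ has a splitting with gap at least $1+\log 2K$ in $X_k$, then $|c_N(\sigma)|\le1/2$, while $S_N\le1$ always. Otherwise the measures $m(\tilde\tau)$ for $\tau\subset\sigma$ are all supported in a set of diameter $O(1)$ in $X_k$. Then $S_N(\sigma)\le C\lambda S(\tilde\sigma)\le2\kappa S(\tilde\sigma)$, and (B) applies.
\end{proof}

To make the cuts we need to measure angles at an apex.

\begin{lemma}[\cite{BHK}, Lem.~4.10]\label{visual}
There is a universal $a_0>0$ with the following property. Put $a=a_0/\delta$, and for $v\in X_{k+1}$ let $\rho_v$ be the path metric with density $ae^{-a|v-\cdot|}$. Then $\rho_v(x,y)$ is within a universal factor of
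$$e^{-a(x|y)_v}\min\{1,a|x-y|\}.$$
\end{lemma}

\begin{construction}[from $j+1$ to $j$]\label{cut}
Put $v=v_{j+1}$, and abbreviate $m_{j+1}$ to $m$. For a $j$-admissible set $\sigma$, let $D(\sigma)$ be its $\rho_v$-diameter, and define $h(\sigma)$ by $D(\sigma)=e^{-ah(\sigma)}$. By Lemma~\ref{visual}, $h(\sigma)$ and the distance from $v$ to $\hull\sigma$ agree up to $O(\delta)$, once both are truncated at $1$.

Let $\Phi$ equal $0$ on $(-\infty,1/2]$, equal $1$ on $[1,\infty)$, and be linear in between. For a $j$-admissible triangle $\tau$ and $x\in\tau$, put
$$\gamma=\Phi\bigl(h(\tau)/6t\bigr),\qquad \psi_x=\Phi\bigl((h(\tau\setminus x)-h(\tau))/t\bigr).$$
By the triangle inequality, at most one $\psi_x$ is nonzero. Let $\mathbf 1_v$ be the point mass at $v$, and define
\begin{align*}
\nu(\tau)&=\sum_x\psi_x\,m(\tau^x)+\Bigl(1-\sum_x\psi_x\Bigr)\bigl(\gamma\,m(\tau)+(1-\gamma)\mathbf 1_v\bigr),\\
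\mu(\tau)&=\gamma\,m(\tau)+(1-\gamma)\nu(\tau).
\end{align*}
Terms with coefficient zero are omitted, and $\nu(\tau)$ is only used when $h(\tau)\le11t$. In that case $\psi_x>0$ implies that the foot of $v$ is on the leg of $x$. By $(*)$, all the triangles that occur are $(j+1)$-admissible.

For $x\in\tau$, let $f_\tau(x)$ be the integral of $\rho_v(\cdot,x)$ against $\mu(\tau)$, with the convention that the integrand equals $D(\tau)$ at $v$. By the triangle inequality and (A$_{j+1}$),
\begin{equation}\label{f}
D(\tau)/2\le\max f_\tau\le C\max\{D(\tau),e^{-a/2}\}.
\end{equation}

Choose $r$ uniformly in $[t,10t]$, and put $\theta=e^{-ar}$. The density of $\theta$ is at most $C\delta/\theta$. Say that $\tau$ is {\em cut} if $\max f_\tau>\theta$. By \eqref{f}, $\tau$ is cut if $r>h(\tau)+O(\delta)$, and is not cut if $r<h(\tau)-O(\delta)$. Let $m^\theta(\tau)$ be $\nu(\tau)$ if $\tau$ is cut, and $m(\tau)$ if not.

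For an oriented tuple $\sigma$ containing no cut triangle, put $\Theta\sigma=\sigma$. For any other, put
$$\Theta\sigma=\sum(-1)^i(v,\sigma_i),$$
where the sum is over the facets $\sigma_i$ containing no cut triangle. In the second case $\Theta\sigma$ is the cone from $v$ on $\Theta\partial\sigma$, as an alternating chain. Induction on dimension shows that $\Theta$ is a chain map. In dimensions at least $3$ every facet contains a triangle, so by $(*)$ the map $\Theta$ takes $j$-admissible tuples to sums of $(j+1)$-admissible ones. Define
$$c_j(\sigma)=\E\,c_{j+1}(\Theta\sigma),\qquad m_j(\tau)=\E\,m^\theta(\tau).$$
Then $c_j$ is an alternating cocycle.
\end{construction}

We now argue by downward induction, assuming (A$_i$), (B$_i$), (C$_i$) for all $i>j$. For $j=N$, the last two follow from Lemma~\ref{terminal}.

\begin{lemma}
Property {\rm(A$_j$)} holds.
\end{lemma}
\begin{proof}
Unwinding the construction, a point $p\in\operatorname{supp}m_j(\tau)$ arises as follows. First $\tau$ is changed to a triangle $\tau'$ by repeatedly replacing a vertex with an apex $v_l$, $l>j$, that is within $12t$ of its leg. Then either $p\in\operatorname{supp}m_N(\tau')$, or $p$ is an apex $v_l$ with $l>j$ that is within $8t$ of all three sides of $\tau'$. In both cases $|p-v_i|\ge1$ for $i\le j$.

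Since apices are $2$ apart, the side of $\tau'$ corresponding to $\hull{y,z}$ lies in the union of $\hull{y,z}$ with the $12t$-balls about those $v_l$, $l>j$, that are within $12t$ of $\hull{y,z}$. So by Lemma~\ref{terminal}, $p$ is joined to $[y,z]$ by a path made of at most one radial segment, at most two segments within $13t$ of such a $v_l$, and $O(1)$ segments of length $O(\delta)$. This path has length less than $2$. It stays at distance at least $\min\{(y|z)_v,1\}-O(\delta)$ from each $v=v_i$ with $i\le j$. Both inequalities in (A$_j$) follow, the second by hyperbolicity.
\end{proof}

In particular, $m_j(\tau)$ is supported within $O(1)$ of the median of $\tau$. The next two lemmas concern a single stage of Construction~\ref{cut}, and use its notation.

\begin{lemma}\label{far}
Let $\sigma$ be $j$-admissible, with $h(\sigma)\le11t$.
\begin{enumerate}
\item[(i)] Let $\tau_1,\tau_2\subset\sigma\cup\{v\}$ be $(j+1)$-admissible triangles with medians within $O(1)$ of $o\in T$, and let $s=|v-o|$. For $u\in\sigma$, the integrals of $\rho_v(\cdot,u)$ against $m(\tau_1)$ and $m(\tau_2)$ differ by at most
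$$CD(\sigma)e^{-s}\,W(m(\tau_1),m(\tau_2)).$$
\item[(ii)] Suppose the distance $s$ from $v$ to the set of medians of $\sigma$ exceeds a suitable constant. Then the foot of $v$ separates $\sigma$ into two parts, and triangles inside one part are never cut. A triangle meeting both parts has $\psi_x=1$, where $x$ is its only vertex in one of the parts. Outside an event of probability $O(\delta e^{-2s})$, either all these triangles are cut or none is.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i) it suffices to show that points $p,p'$ in the two supports satisfy
$$\rho_v(p,p')\le CD(\sigma)e^{-s}\min\{1,|p-p'|\}.$$
If $s$ exceeds a constant, then $(p|p')_v\ge s/2$, and this follows from Lemma~\ref{visual}, since $D(\sigma)\ge e^{-11ta}$ and $a$ is large. Now let $s=O(1)$. If $|p-p'|\le1/2$, then $(p|p')_v\ge3/4$, and Lemma~\ref{visual} applies again. If $|p-p'|>1/2$, use $\rho_v(p,p')\le CD(\sigma)$, which follows from (A$_{j+1}$).

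In (ii), each part has $\rho_v$-diameter at most $e^{-a(s-O(1))}$. For a triangle meeting both parts, $\mu(\tau)$ is supported within the same $\rho_v$-distance of the part containing two of its vertices. Hence $\max f_\tau=D(\sigma)(1+O(e^{-as/2}))$. The claims follow, using the bound on the density of $\theta$.
\end{proof}

Given $o,o'\in T$, say that $u$ is {\em beyond} $o'$ if $o'\in\hull{o,u}$.

\begin{lemma}\label{compare}
Let $\tau=\{x,y,z\}$ and $\tau'=\{x,y,w\}$ be $j$-admissible with the same median $o$. Suppose $z,w$ are beyond $o'$, where $|o-o'|\ge4$, and $v$ is not. Put $s=|v-o|$ and $s'=|v-o'|$. Let $\Delta$ bound the $W$-distance between the values of $m$ on each of the pairs $(\tau,\tau')$, $(\tau^x,\tau'^x)$, $(\tau^y,\tau'^y)$, whenever both members occur in the construction.

Then the probability that exactly one of $\tau,\tau'$ is cut is at most
$$\eta=C\delta(e^{-4s'}+e^{-s}\Delta).$$
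If either can be cut, their corresponding coefficients $\gamma$ and $\psi$ also differ by at most $\eta$.
\end{lemma}
\begin{proof}
Corresponding sides of $\tau$ and $\tau'$ are at equal distances from $v$ in $T$. So we may assume $h(\tau),h(\tau')\le11t$, as otherwise neither is ever cut. For the same reason all the quantities in question are $O(\delta)$, which settles the case $s'\le1$.

If $s'>1$, we use $\rho_v(z,w)\le Ce^{-as'}$. Only values of $h$ up to $13t$ affect the coefficients, and corresponding values in this range differ by $O(\delta e^{-as'/2})$. Hence the coefficients differ by $O(\delta e^{-4s'})$. Now compare $\mu(\tau)$ and $\mu(\tau')$ term by term, noting that $\tau^z=\tau'^w$. By Lemma~\ref{far}(i), $\max f_\tau$ and $\max f_{\tau'}$ differ by at most $CD(\tau)(e^{-4s'}+e^{-s}\Delta)$. The probability that $\theta$ lies between them is at most $\eta$.
\end{proof}

\begin{lemma}
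Property {\rm(C$_j$)} holds.
\end{lemma}
\begin{proof}
Since $W\le1$, and $|c_j|\le d+1$ by (B$_{j+1}$), we may assume $\ell\ge4$. Let $\hull{o,o'}$ be the shortest segment between the hulls of the two parts of the splitting.

We treat the measures first, with $o$ the common median of the two triangles. For $i\ge j$, let $\Delta_i$ be the maximum of $W(m_i(x,y,z),m_i(x,y,w))$ over all pairs of $i$-admissible triangles with median $o$ and with $z,w$ beyond $o'$. Then $\Delta_N\le e^{-\ell}$ by Lemma~\ref{terminal}. Consider such a pair at stage $i<N$, with $v=v_{i+1}$.

If $v$ is beyond $o'$, both measures are averages of the measures $m_{i+1}(x,y,u)$ for $u\in\{z,w,v\}$. So their distance is at most $\Delta_{i+1}$.

Otherwise, Lemma~\ref{compare} matches the two measures term by term, apart from a mass $O(\eta)$. Matched terms are at distance at most $\Delta_{i+1}$. The remaining mass can be transported at cost at most $\min\{1,CKe^{s'-\ell}\}$ per unit. This is trivial if $s'\ge\ell-1$. If $s'<\ell-1$, all the terms have the form $m_{i+1}(x,y,u)$ with $u\in\{z,w,v\}$, the gaps involved are at least $\ell-s'$, and (C$_{i+1}$) applies. Thus
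$$\Delta_i\le(1+C\delta e^{-s})\Delta_{i+1}+C\delta Ke^{-\ell}e^{-3s'}.$$
By \eqref{sum}, $\Delta_j\le2(1+C\delta K)e^{-\ell}\le(K/2)e^{-\ell}$.

We turn to the cocycle. Start with the given split simplex, and consider all admissible simplices obtained from it by repeatedly replacing a vertex with an apex whose foot is on its leg. They all have the same medians, and a splitting with the same segment $\hull{o,o'}$. Let $M_i$ be the maximum of $|c_i|$ on the $i$-admissible ones, so that $M_N\le e^{-\ell}$. Let $\sigma=A\sqcup B$ be one of them at stage $i<N$. Put $v=v_{i+1}$, and let $s$ be the distance from $v$ to the set of medians.

Call $\theta$ {\em tame} if $\Theta\sigma$ is $0$, or $\sigma$, or $\sigma^x$ with the foot of $v$ on the leg of $x$. In that case $|c_{i+1}(\Theta\sigma)|\le M_{i+1}$. We claim that $\theta$ fails to be tame with probability $O(\delta e^{-2s})$. For large $s$ this follows from Lemma~\ref{far}(ii). For bounded $s$ it suffices to see that $\theta$ is tame unless $|r-h(\sigma)|=O(\delta)$. If $r$ is smaller than this, nothing is cut. If $r$ is larger and some facet $\sigma\setminus x$ contains no cut triangle, then this facet is farther from $v$ than $\hull\sigma$ is. So the foot is on the leg of $x$, every triangle containing $x$ is cut, and $\Theta\sigma=\sigma^x$.

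Now suppose $\theta$ is not tame. Name the parts so that $o\in\hull A$ and $|v-o|\le|v-o'|$. The distance from $\hull{A\cup\{v\}}$ to $\hull B$ is at least $\ell-s$. So by (C$_{i+1}$), each term of $\Theta\sigma$ contributes at most $Ke^{s-\ell}$, unless $B=\{z,w\}$ and the term omits $z$ or $w$.

If both of these exceptional terms occur, then $\sigma\cup\{v\}$ is $(i+1)$-admissible. The cocycle identity on it expresses their sum using $\sigma$ and the terms that omit a vertex of $A$, and each of those is again bounded by $Ke^{s-\ell}$.

If just one occurs, then for some $x,y\in A$ exactly one of $\{x,y,z\}$ and $\{x,y,w\}$ is cut. Here $|v-o'|\ge\max\{\ell/2,s\}$, so by Lemma~\ref{compare} and (C$_{i+1}$) this has probability at most $C\delta Ke^{-\ell}e^{-s}$. On this event we use $|c_{i+1}|\le1$.

Altogether $M_i\le M_{i+1}+C\delta Ke^{-\ell}e^{-s}$. By \eqref{sum}, $M_j\le(K/2)e^{-\ell}$.
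\end{proof}

\begin{lemma}
Property {\rm(B$_j$)} holds.
\end{lemma}
\begin{proof}
If the given simplex has a splitting with gap at least $\log K$, then $|c_j|\le1/2$ on it by (C$_j$), and we are done. Otherwise all its medians lie within $O(1)$ of a point $o$.

Define a Markov chain $\xi_j,\dots,\xi_N$ starting at the given simplex, using independent thresholds at the different stages. If $\xi_i=\sigma$ and $v=v_{i+1}$, let $\xi_{i+1}$ be $\sigma$ if nothing is cut, and $\sigma^x$ if the cut triangles are exactly those containing $x$. In these cases $\xi_{i+1}=\Theta\sigma$. In all other cases let $\xi_{i+1}$ be an absorbing state $\dagger$, on which we put $c_l=0$ and $S_l=1$ for all $l$.

The medians stay within $O(1)$ of $o$ along the chain. Indeed, they are unchanged when the foot of $v$ is on the leg of $x$. If it is not, then $v$ is within $12t$ of the hull of the medians, because all triangles containing $x$ pass within $12t$ of $v$. The hull then grows only inside $B(v,12t)$. These changes do not accumulate, since apices are $2$ apart.

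Condition on $\xi_i=\sigma$. Put $s=|v-o|$, $D=D(\sigma)$, $m=m_{i+1}$ and $U=\E\,S_{i+1}(\xi_{i+1})$. We claim that
\begin{gather}
\Pr(\xi_{i+1}=\dagger\text{ and }\Theta\sigma\ne0)\le C\delta e^{-s}U,\label{bad}\\
S_i(\sigma)\le CU,\quad\text{and}\quad S_i(\sigma)\le U\text{ if $s$ exceeds a constant}.\label{spread}
\end{gather}
If $h(\sigma)>11t$, nothing is cut and both are clear. So assume $h(\sigma)\le11t$.

Let $Z$ be the event that $\theta\ge D/4$, and that $f_{\tau'}(u)\le\theta<f_\tau(u)$ for some triangles $\tau,\tau'\subset\sigma$ and some $u\in\tau\cap\tau'$. By \eqref{f}, $\Pr(Z)=O(\delta)$.

The event in \eqref{bad} is contained in $Z$. For on it, some triangle is cut, all cut triangles contain a common vertex $x$, and some triangle containing $x$ is not cut. By \eqref{f}, $D(\sigma\setminus x)\le2\theta$ and $x$ is within $2\theta$ of another vertex, so $D\le4\theta$. Every vertex lies in an uncut triangle, while $f_\tau(u)>\theta$ for some $\tau$ and $u$.

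There are now three cases.

{\em Case 1: every facet has $h\le9t$.} With probability at least $1/10$ every facet contains a cut triangle, so $U\ge1/10$. Also $v$ is within $10t$ of the hull of the medians, so $s=O(1)$. Both claims follow.

{\em Case 2: $h(\sigma)\le7t$, and $h(\sigma\setminus x)>9t$ for some $x$.} Then $\xi_{i+1}=\sigma^x$ with probability at least $1/5$, so $S_{i+1}(\sigma^x)\le5U$. Also $\sigma^y$ is impossible for $y\neq x$. A triangle not containing $x$ has $\mu(\tau)=m(\tau)$. A triangle containing $x$ has $\psi_x=1$, so that
$$\mu(\tau)=\gamma\,m(\tau)+(1-\gamma)m(\tau^x).$$
If $\gamma>0$ here, then $h(\sigma)\ge3t-O(\delta)$. Hence $\xi_{i+1}=\sigma$ with probability at least $1/5$, and $S_{i+1}(\sigma)\le5U$. The simplices $\sigma$ and $\sigma^x$ have a triangle in common, so all the measures occurring in the $\mu(\tau)$ are within $10U$ of each other.

{\em Case 3: $h(\sigma)>7t$.} Then $\mu(\tau)=m(\tau)$ for all $\tau\subset\sigma$, and $\xi_{i+1}=\sigma$ with probability at least $1/2$. So these measures are within $S_{i+1}(\sigma)\le2U$ of each other.

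In Cases 2 and 3, Lemma~\ref{far}(i) gives $|f_\tau(u)-f_{\tau'}(u)|\le CDe^{-s}U$. Hence $\Pr(Z)\le C\delta e^{-s}U$, which proves \eqref{bad}.

To prove \eqref{spread}, let $S^\theta$ be the maximum of $W(m^\theta(\tau),m^\theta(\tau'))$ over $\tau,\tau'\subset\sigma$. By convexity, $S_i(\sigma)\le\E\,S^\theta$. We have $S^\theta\le S_{i+1}(\xi_{i+1})$, except possibly when $\xi_{i+1}=\sigma^x$ and $\psi_x<1$ for a triangle containing $x$. This exception does not arise in Case 2, nor for large $s$, by Lemma~\ref{far}(ii). In those situations $S_i(\sigma)\le U$.

It remains to treat $\xi_{i+1}=\sigma^x$ in Case 3. Suppose some $\tau=\{x,y,z\}$ has $\psi_y>0$. Then $\rho_v(x,z)\le e^{-at/2}D$. Since $D(\sigma\setminus x)\le2\theta$, we get $D\le4\theta$. By (A$_{i+1}$), both $f_\tau(x)$ and $f_\tau(z)$ are less than $\theta$. As $\tau$ is cut, $f_\tau(y)>\theta$. But $y$ also lies in an uncut triangle, so $Z$ occurs.

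Outside $Z$, therefore, each $m^\theta(\tau)$ is an average of $m(\tau)$ and, if $x\in\tau$, of $m(\tau^x)$. Hence $S^\theta\le2S_{i+1}(\sigma)+2S_{i+1}(\sigma^x)$. Since $S_{i+1}(\sigma)\le2U$ and $\Pr(Z)\le CU$, taking expectations proves \eqref{spread}.

Finally, put $u_i=\E\,S_i(\xi_i)$. Only $O(1)$ apices are within a bounded distance of $o$, so \eqref{spread} gives $u_i\le Cu_N$ for all $i\ge j$. By \eqref{bad} and (B$_{i+1}$),
$$\E|c_i(\xi_i)|\le\E|c_{i+1}(\xi_{i+1})|+C\delta e^{-|v_{i+1}-o|}u_{i+1}.$$
Lemma~\ref{terminal} gives $\E|c_N(\xi_N)|\le1-u_N/2$. Summing with \eqref{sum}, we obtain
$$|c_j(\xi_j)|+\kappa S_j(\xi_j)\le1-u_N/2+C(\delta+\kappa)u_N\le1,$$
provided $\delta$ and $\kappa$ are small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{step}]
Every subset of $F$ is $0$-admissible. Let $\bar c$ and $\bar m$ be the averages of $c_0$ and $m_0$ over all orderings of $v_1,\dots,v_N$.

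The formulas in Constructions~\ref{last} and~\ref{cut} do not involve $T$, which served only to check admissibility and to make estimates. If $F$ is enlarged, the new apices are at distance at least $1/5-O(\delta)$ from the hulls of the old tuples, and so never cut them. Also, a uniformly random order restricts to a uniformly random order on a subset. Thus the values of $\bar c$ and $\bar m$ do not depend on $F$, and they are equivariant.

Taking $|F|=d+2$ shows that $\bar c$ is a cocycle. Conditions (A), (B), (C) follow from (A$_0$), (B$_0$), (C$_0$) by convexity. The factor $2$ in (C$_0$) absorbs the difference between gaps in $T$ and in $X_{k+1}$.

If $\sigma$ has diameter at most $1$ in $X_k$, then no apex is within $1/5$ of $[\pi\sigma]$, and $\sigma$ is a lift of $\pi\sigma$ by Lemma~\ref{DG}(iii). Hence $\bar c(\pi\sigma)=c(\sigma)$.
\end{proof}

\begin{remark}
The argument breaks down for $d=2$, as it must. In that dimension $\Theta$ replaces every cut triangle by three triangles, however well the centers have been chosen.
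\end{remark}

\begin{remark}
Calegari \cite{Calegari_laws} also asks whether stable $w$-length can be nonzero in a group with a law. An example of Ivanov \cite{Ivanov} shows that it can. In his group a word $w$ takes exactly two values, the identity and an element $z$ of infinite order. The set of values is conjugation invariant, so $z$ is central, and $[w,u]$ is a law for a new variable $u$. But writing $z^n$ as a product of values of $w$ and their inverses takes $n$ factors, so the stable $w$-length of $z$ is $1$.
\end{remark}

We do not know how close the rate in part (1) is to the truth. In degrees above three, our examples are built from quotients of free Burnside groups, and the argument does not show that the classes survive pullback.

\begin{question}
For $r\ge2$ and large odd $n$, is $H^d_b(B(r,n);\R)$ nonzero for $d\ge4$?
\end{question}

\end{document}
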